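\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.3cm]{geometry}
\setlist[enumerate,1]{label={(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ep}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Lie}{Lie}

\title{Regular orbits of irreducible linear groups: the square-root threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

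\begin{document}

\begin{abstract}
Fix $\delta>0$. We prove that, with finitely many exceptions, every finite primitive linear group $H\leq \GL(V)$ with $|H|^{2+\delta}\leq |V|$ has a regular orbit on $V$. The same holds for every irreducible group when the field has order at least a suitable power of $2\dim V$. The exponent $2$ is best possible, and there is a corresponding result for bases of any size. We also show that an irreducible algebraic group $G\leq\GL(V)$, in any characteristic, acts generically freely whenever $\dim V>2\dim G$. This too is sharp, and its proof uses no classification.
\end{abstract}
\maketitle

\section{Introduction}

Let $H\leq \GL(V)$ be a linear group. A vector is \emph{regular} if its stabiliser in $H$ is trivial, and its orbit is then a \emph{regular orbit}. Regular orbits were central to the solution of the $k(GV)$ problem. They also govern the affine case of the classification of primitive permutation groups with a base of size two, since $VH$ has such a base precisely when $H$ has a regular vector.

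More generally, a \emph{base} for $H$ is a tuple of vectors with trivial stabiliser, and $b(H)$ denotes the least length of a base. If $V$ is finite, then $b(H)\geq \log|H|/\log|V|$. Pyber's conjecture, proved by Duyan, Halasi and Mar\'oti \cite{DHM}, says that for irreducible $H$ this is not far from the truth. Halasi, Liebeck and Mar\'oti \cite{HLM} obtained the explicit bound $b(H)\leq 2\log|H|/\log|V|+25$. Because of its additive term, such a bound never produces a regular orbit, however small $H$ is.

The existence of regular orbits has instead been studied one family at a time. For groups that are close to simple, the coprime case is due to Goodwin \cite{Go} and K\"ohler and Pahlings \cite{KP}, and the alternating and sporadic groups are treated in \cite{FOS,FMOW}. Lee \cite{Lee1,Lee2} deals with the groups of Lie type in cross characteristic, and with $\mathrm{PSL}_n(q)$ in defining characteristic. For simple algebraic groups, the generic stabilisers were determined by Guralnick and Lawther \cite{GL}; see also Garibaldi and Guralnick \cite{GG}. In characteristic zero there are classifications for connected semisimple groups by \'Elashvili \cite{El} and Popov \cite{Po}.

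In all of this work, a regular orbit exists once the module is large compared with the group. The purpose of this paper is to prove such a statement with no assumption on the abstract structure of the group, and to find the exact threshold. Recall that an irreducible group is \emph{primitive} if it permutes the summands of no proper direct decomposition of $V$. Our main result is the following.

\begin{theorem}\label{main}
For every $\delta$ with $0<\delta<1/2$ there is a constant $c=c(\delta)$ with the following property. Let $V=\F_q^d$, let $H\leq\GL(V)$ be irreducible, and let $b$ be a positive integer such that
\[
|H|^{2+\delta}\leq |V|^b.
\]
Suppose that one of the following holds:
\begin{enumerate}
\item $H$ is primitive and $|V|\geq c$;
\item $q^b\geq (2d)^c$.
\end{enumerate}
Then the proportion of $b$-tuples of vectors that are bases for $H$ is greater than $1-\delta$.
\end{theorem}

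For algebraic groups the loss of $\delta$ and the side conditions disappear.

\begin{theorem}\label{alg}
Let $V$ be a finite-dimensional vector space over an algebraically closed field of any characteristic. Let $G\leq\GL(V)$ be a closed irreducible subgroup, not necessarily connected. If
\[
b\dim V>2\dim G,
\]
then every point in some dense open subset of $V^b$ has trivial stabiliser in $G$, even as a group scheme. In particular, $G$ acts generically freely on $V$ if $\dim V>2\dim G$.
\end{theorem}

Taking $b=1$ in Theorem \ref{main}, we obtain the following criterion.

\begin{corollary}\label{cor}
For every $\delta$ with $0<\delta<1/2$ there is a constant $c$ with the following property. An irreducible group $H\leq \GL(V)=\GL_d(q)$ with $|H|^{2+\delta}\leq|V|$ has a regular orbit in each of these cases:
\begin{enumerate}
\item $H$ is primitive and $|V|\geq c$;
\item $q\geq(2d)^c$;
\item $H$ permutes the summands of a decomposition $V=W_1\oplus\dots\oplus W_k$, where $|W_1|\geq c$, and the stabiliser of $W_1$ induces on it a primitive group $L$ with $|L|^{2+\delta}\leq|W_1|$.
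\end{enumerate}
In cases {\rm(i)} and {\rm(ii)}, every vector is a sum of two regular vectors.
\end{corollary}

\begin{remark}\label{rem}
\begin{enumerate}
\item The exponent $2$ in Corollary \ref{cor} is optimal. The group $\mathrm{O}_2^-(q)$ has order $2(q+1)$ and is primitive for $q>3$, and every vector is fixed by one of its reflections. Likewise $\mathrm{O}_2^-(q)\wr C_k$ has no regular orbit on $V=\F_q^{2k}$, and its order is $|V|^{1/2+o(1)}$ as $q\to\infty$.
\item Theorems \ref{main} and \ref{alg} are sharp for every $b$. In characteristic other than $2$, the group $G=\mathrm{O}_{b+1}$ satisfies $b\dim V=2\dim G$. A generic $b$-tuple spans a non-degenerate hyperplane, and so is fixed by a reflection. The same example over a large finite field applies to Theorem \ref{main}.
\item Condition (ii) of Theorem \ref{main} is also needed, up to the value of $c$. For $q$ odd, a base for $\{\pm1\}\wr C_d\leq\GL_d(q)$ cannot vanish in any coordinate. So at most a proportion $(1-q^{-b})^d$ of the $b$-tuples are bases.
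\item The last assertion of Corollary \ref{cor} is the affine form of the common neighbour conjecture of Burness and Giudici \cite{BG20}. Rizzoli and Thomas \cite{RT} have shown that this conjecture is false in general.
\item Corollary \ref{cor} does not cover every imprimitive group over a small field. We do not know whether its first conclusion holds for all irreducible groups with $|V|$ large. We have not computed $c(\delta)$, and for groups close to simple the results cited above are more precise than ours.
\item The proof of Theorem \ref{main} uses the classification of finite simple groups. The proof of Theorem \ref{alg} uses neither this nor the classification of simple algebraic groups or their modules.
\end{enumerate}
\end{remark}

As in the work cited above, we bound the union of the fixed spaces of the non-identity elements. The new ingredient is a sharp estimate for the number of elements with a large fixed space. Roughly, if $H$ is irreducible of degree $d$, then at most $|H|^{2s/d}$ of its elements have a fixed space of codimension $s$. For algebraic groups, we deduce the dimension form of this statement from Kempf's theory of instability. We then transfer it to finite groups.

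In Section \ref{prelim} we collect known results, and in Section \ref{tech} we prove the inequalities on which the paper rests. Theorem \ref{alg} is proved in Section \ref{secalg}. The proof of Theorem \ref{main} occupies Sections \ref{secsimple} and \ref{secgen}, which deal with simple groups and with general irreducible groups respectively.

\section{Preliminaries}\label{prelim}

Throughout, $K$ is an algebraically closed field, and logarithms are to base $2$. When we deal with finite groups, $K$ has characteristic $p>0$. The letter $C$ denotes a positive constant whose value may change from line to line. It is absolute unless we say otherwise.

\subsection{Eigenspaces and tensor products}
For a $K$-space $M$ and $x\in\GL(M)$, put
\[
\nu(x)=\min_{\lambda\in K}\frac{\rk(x-\lambda)}{\dim M}.
\]
This depends only on the conjugacy class of the image of $x$ in $\mathrm{PGL}(M)$. Moreover $\nu(x^{-1})=\nu(x)$ and $\nu(xy)\leq\nu(x)+\nu(y)$.

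\begin{lemma}\label{tensor}
\begin{enumerate}
\item We have $\nu(x\otimes y)\geq\nu(x)$.
\item Let $r$ be prime, let $\dim M\geq2$, and let $z$ be the cyclic shift of the factors of $M^{\otimes r}$. Then $\nu(z)\geq1/4$, and $\nu(z)\geq1/2$ if $r$ is odd.
\end{enumerate}
\end{lemma}
\begin{proof}
If $y$ is triangular, then $x\otimes y$ is block triangular, and its diagonal blocks are scalar multiples of $x$. This gives (i). For (ii), put $m=\dim M$. Then $z$ permutes a basis in $m+(m^r-m)/r$ cycles, and each cycle contributes at most one dimension to any eigenspace. Hence $\nu(z)\geq(1-1/r)(1-m^{1-r})$.
\end{proof}

\subsection{Representations of simple groups}
Let $T$ be a non-abelian finite simple group, and let $M$ be a non-trivial irreducible projective representation of $T$ over $K$, of dimension $m$. Write $\Aut_M(T)$ for the group of automorphisms of $T$ that fix the equivalence class of $M$. It embeds in $\mathrm{PGL}(M)$, so $\nu$ is defined on it.

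\begin{lemma}\label{crude}
If $1\neq x\in\Aut_M(T)$, then $\log|x^T|\leq C\nu(x)\log|T|$.
\end{lemma}
\begin{proof}
The set $S=(x^{-1})^Tx^T$ is a normal subset of $T$ of size at least $|x^T|$. By a theorem of Liebeck and Shalev \cite[Theorem 1.1]{LS01}, we have $T=S^t$ for some $t\leq C\log|T|/\log|x^T|$. So $\nu\leq2t\nu(x)$ on $T$. Now $T$ is generated by two elements, and they have no common eigenvector. Hence one of them has $\nu\geq1/2$.
\end{proof}

\begin{proposition}[{\cite{LaS,Ja,Wa}}]\label{degrees}
\begin{enumerate}
\item If $T$ is neither alternating nor of Lie type in characteristic $p$, then $\log|T|\leq C(\log m)^2$.
\item If $T=A_n$ with $n$ sufficiently large, then $M$ is the fully deleted permutation module or $m\geq n^2/5$.
\end{enumerate}
\end{proposition}

\subsection{Prime order elements in groups of Lie type}\label{lie}
Suppose that $T=O^{p'}(G^\sigma)$, where $G$ is a simple adjoint algebraic group of rank $l$ and $\sigma$ is a Steinberg endomorphism. Let $Q$ be the absolute value of the eigenvalues of $\sigma$ on the character group of a $\sigma$-stable maximal torus. Then $Q^{\dim G}\leq Cl|T|$. We use the terms inner-diagonal, graph, field and graph-field automorphism as in \cite[Definition 2.5.13]{GLS}. The first two kinds lie in the extension of $G$ by its diagram automorphisms, so $\dim x^G$ is defined for them.

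\begin{proposition}[{\cite[\S13]{St}}]\label{steinberg}
Let $\tilde G$ be the simply connected cover of $G$. For each Steinberg endomorphism $\psi$ of $\tilde G$ there is a set $\mathcal M_\psi$ of irreducible rational $\tilde G$-modules, defined by bounds on the highest weight, which restricts bijectively to the set of irreducible $K\tilde G^\psi$-modules. The members of $\mathcal M_{\psi^r}$ are the modules
\[
M_0\otimes M_1^{\psi}\otimes\dots\otimes M_{r-1}^{\psi^{r-1}}\qquad(M_i\in\mathcal M_\psi),
\]
and this expression is unique.
\end{proposition}

\begin{proposition}\label{classes}
Let $x\in\Aut(T)$ have prime order $r$.
\begin{enumerate}
\item If $x$ is a field or graph-field automorphism, then $\langle x\rangle$ is $G^\sigma$-conjugate to the group generated by the restriction of a Steinberg endomorphism $\psi$ with $\psi^r=\sigma$. There are at most $CQ^{(\dim G)/2}$ involutions of these two kinds.
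\item Suppose that $l$ is bounded. Then there are boundedly many $G^\sigma$-classes of unipotent elements, of graph automorphisms of prime order, and of $\sigma$-stable maximal tori. If $x$ is inner-diagonal or graph, then its $G^\sigma$-class has size $O(Q^{\dim x^G})$.
\item Suppose that $l>8$, and let $D\geq1$. Then at most $CQ^{D(1+C/l)}$ inner-diagonal or graph automorphisms $x$ of prime order satisfy $\dim x^G\leq D$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) is \cite[Proposition 4.9.1]{GLS} together with the order formulae. Part (ii) is a standard consequence of the Lang--Steinberg theorem.

For (iii) we use the description of the classes and centralisers in \cite[Chapter 3]{BG16}; compare \cite[\S3]{LS99}. The graph automorphisms in type $A_l$ form boundedly many classes, each of size at most $CQ^{\dim x^G}$. Any other $x$ acts projectively on the natural module. Let $j\geq1$ be the codimension of its largest eigenspace there, so that $\dim x^G\geq jl/C$.

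For given $j$ there are at most $Q^{Cj}$ classes. Indeed, after scaling there are at most $Q^{Cj}$ Jordan forms, and each accounts for at most $C^j$ classes. The reductive part of the centraliser has at most $j+2$ classical factors, so each class has size at most $Q^{\dim x^G+Cj}$. Now sum over $j\leq CD/l$.
\end{proof}

\subsection{Instability}
Let $\Gamma$ be a connected semisimple group acting linearly on a $K$-space. A non-zero vector is \emph{unstable} if the closure of its orbit contains $0$.

\begin{theorem}[{Kempf \cite[Theorem 3.4, Corollary 3.5]{Ke}}]\label{kempf}
If $\omega$ is unstable, then the stabiliser in $\Gamma$ of the line $K\omega$ lies in a proper parabolic subgroup of $\Gamma$.
\end{theorem}

The parabolic subgroup in question is the one attached to the optimal destabilising cocharacters of $\omega$, and it is unchanged when $\omega$ is multiplied by a scalar.

\section{Techniques}\label{tech}

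Let $V$ be a $K$-space of dimension $d$. For subspaces $U$ and $E$ of $V$ with $\dim U=\operatorname{codim}E=s$, put
\[
Z_1=\{X\in\End(V): XE\subseteq U\},\qquad Z_2=\{X\in\End(V): XV\subseteq U,\ XE=0\}.
\]
The next result is our main tool. The idea of applying Kempf's theorem to a subspace of a tensor product goes back to work on the semistability of tensor products; see Ramanan and Ramanathan \cite{RR} and Totaro \cite{To}.

\begin{proposition}\label{key}
Let $G\leq\GL(V)$ be irreducible, and let $\fa$ be a subspace of $\End(V)$ that is invariant under conjugation by $G$. Then
\[
\dim(\fa\cap Z_1)+\dim(\fa\cap Z_2)\leq\frac{2s}{d}\dim\fa.
\]
\end{proposition}
\begin{proof}
We may assume that $\fa\neq0$. Let $\Gamma=\SL(V)\times\SL(V)$ act on $\End(V)$ by $(y,z)X=yXz^{-1}$. Let $\omega\in\Lambda^{\dim\fa}\End(V)$ be the wedge product of a basis of $\fa$.

Each element of $G$ has a scalar multiple $y\in\SL(V)$, and $(y,y)$ stabilises $K\omega$. A proper parabolic subgroup of $\Gamma$ fixes a proper non-zero subspace in one of the two copies of $V$. Since $G$ is irreducible, no such subgroup contains all the pairs $(y,y)$. By Theorem \ref{kempf}, $\omega$ is not unstable.

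Write $V=U\oplus U'=E\oplus E'$. For $\tau\in K^\times$, let $y(\tau)$ act as $\tau^{d-s}$ on $U$ and as $\tau^{-s}$ on $U'$. Let $z(\tau)$ act as $\tau^{s}$ on $E$ and as $\tau^{s-d}$ on $E'$. This defines a cocharacter of $\Gamma$. Its weights on $\End(V)$ are
\[
\begin{array}{cl}
2d-2s&\text{on }\Hom(E',U),\\
d-2s&\text{on }\Hom(E,U)\oplus\Hom(E',U'),\\
-2s&\text{on }\Hom(E,U').
\end{array}
\]
The first of these spaces is $Z_2$, and the sum of the first two is $Z_1$. Choose a basis of $\fa$ adapted to the chain $\fa\cap Z_2\leq\fa\cap Z_1\leq\fa$. We see that every weight occurring in $\omega$ is at least
\[
d\dim(\fa\cap Z_1)+d\dim(\fa\cap Z_2)-2s\dim\fa.
\]
If this were positive, then $\omega$ would be unstable.
\end{proof}

\begin{proposition}\label{dimension}
Let $G\leq\GL(V)$ be closed and irreducible, with Lie algebra $\g$, and let $a\in\GL(V)$. Then each of the varieties
\[
\{g\in Ga:\rk(g-1)=s\},\qquad\{Y\in\g:\rk Y=s\}
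\]
has dimension at most $(2s/d)\dim G$.
\end{proposition}
\begin{proof}
The variety of endomorphisms of rank $s$ is smooth. Its tangent space at $Y$ is $Z_1$, formed with $E=\ker Y$ and $U=YV$. So the tangent space to the second variety at $Y$ lies in $\g\cap Z_1$.

For a point $g$ of the first variety, take $Y=g-1$. The tangent space to $Ga$ at $g$ is $\g g$, and $gE=E$. So the tangent space to the first variety lies in $(\g\cap Z_1)g$. In both cases, apply Proposition \ref{key} with $\fa=\g$.
\end{proof}

The term involving $Z_2$ will let us count semisimple elements that vary in a family, without paying for the scalars that normalise their eigenvalues.

\begin{proposition}\label{torus}
Let $G\leq\GL(V)$ be closed, connected and irreducible, and put $G_1=K^\times G$. Let $x\in G_1$ be semisimple, with $\rk(x-1)=s\leq d/2$. Let $B\leq G_1$ be a torus that commutes with $x$ and acts trivially on $\ker(x-1)$. Then
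\[
\dim x^G+\dim B\leq\frac{2s}{d}\dim G.
\]
\end{proposition}
\begin{proof}
If $\dim B=0$, this follows from Proposition \ref{dimension}. Suppose that $\dim B\geq1$. Take $\fa=\Lie G_1$, $E=\ker(x-1)$ and $U=(x-1)V$. Then $V=E\oplus U$, and $B$ preserves both summands. Hence $\Lie B\leq\fa\cap Z_2$.

The space $(\mathrm{Ad}\,x-1)\fa$ lies in $\fa\cap Z_1$. As $x$ is semisimple, this space has dimension $\dim x^G$ and meets $\Lie B$ trivially. Proposition \ref{key} therefore gives
\[
\dim x^G+2\dim B\leq\frac{2s}{d}(\dim G+1)\leq\frac{2s}{d}\dim G+1,
\]
and the result follows.
\end{proof}

Our last tool is a form of the measuring argument of Chermak and Delgado \cite{CD}.

\begin{lemma}\label{shearer}
Let a finite group $H\leq\GL(V)$ permute the summands of $V=W_1\oplus\dots\oplus W_k$ transitively, and let $R$ be a normal subgroup of $H$ fixing each summand. For $S\subseteq\{1,\dots,k\}$, let $R_S$ consist of the elements of $R$ that act trivially on every $W_i$ with $i\notin S$. Then $|R_S|\leq|R|^{|S|/k}$.
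\end{lemma}
\begin{proof}
We have $R_S\cap R_{S'}=R_{S\cap S'}$ and $R_SR_{S'}\leq R_{S\cup S'}$. So the function $h(S)=\log|R_S|-(|S|/k)\log|R|$ satisfies
\[
h(S)+h(S')\leq h(S\cap S')+h(S\cup S').
\]
It follows that the sets maximising $h$ are closed under unions. The largest of them is $H$-invariant, so it is empty or the whole set. In either case the maximum is $0$.
\end{proof}

\section{Proof of Theorem \ref{alg}: Algebraic groups}\label{secalg}

Put $d=\dim V$, and let $1\leq s\leq d$. An element $g$ with $\rk(g-1)=s$ fixes a subspace of $V^b$ of dimension $b(d-s)$. By Proposition \ref{dimension}, the points of $V^b$ that are fixed by some such $g\in G$ form a constructible set of dimension at most
\[
b(d-s)+\frac{2s}{d}\dim G=bd-\frac sd\,(bd-2\dim G)<bd.
\]
The same bound holds for the set of points annihilated by some element of $\Lie G$ of rank $s$.

Outside the closures of these finitely many sets, the stabiliser has no non-identity point and has zero Lie algebra. It is therefore the trivial group scheme. \qed

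\section{Proof of Theorem \ref{main}: Simple groups}\label{secsimple}

Let $T$, $M$ and $m$ be as in Section \ref{prelim}. For $0\leq f<1/2$, let $A(f)$ be the set of $x\in\Aut_M(T)$ such that $x$ is trivial or of prime order, and $\nu(x)\leq f$. This section is devoted to the following result.

\begin{theorem}\label{simple}
For every $\ep$ with $0<\ep<1$ there is a constant $n_\ep$ with the following property. If $|T|\geq n_\ep$, and $T$ is alternating or of Lie type in characteristic $p$, then
\[
|A(f)|\leq|T|^{(2+\ep)f}\,2^{\ep fm}.
\]
\end{theorem}

We may assume that $A(f)$ contains an element $x\neq1$. Then $|T|\leq|x^T|!$, so Lemma \ref{crude} shows that $|T|^f\to\infty$ as $|T|\to\infty$. Hence any constant depending only on $\ep$ is at most $|T|^{\ep f/2}$ once $|T|$ is large.

\begin{proposition}
Theorem \ref{simple} holds if $T=A_n$.
\end{proposition}
\begin{proof}
Put $s=fm$. Let $1\neq x\in A(f)\subseteq S_n$, and suppose that $x$ moves $j$ points. At most $n^j$ permutations move $j$ or fewer points, so it suffices to bound $j$.

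First let $M$ be the fully deleted permutation module, so that $n-2\leq m\leq n-1$. If $j<n$, then $x-1$ has the same rank on $M$ as on the permutation module, and this is at least $j/2$. If $j=n$, the rank is at least $n/2-2$. For $\lambda\neq1$, the rank of $x-\lambda$ is also at least $n/2-2$. Thus $s\geq(1-4/n)j/2$, and so $|A(f)|\leq n^{(2+o(1))s}$. On the other hand, $|T|^{f}\geq(n!/2)^{s/n}=n^{(1-o(1))s}$. This gives the result.

Otherwise $m\geq n^2/5$, by Proposition \ref{degrees}. Since $x$ has prime order, we have $|x^T|\geq\frac12(\sqrt n/3)^j$. Lemma \ref{crude} now gives $j\leq Cfn\leq Cs/n$. Hence $|A(f)|\leq n^{Cs/n}\leq2^{\ep s}$ for large $n$.
\end{proof}

\begin{proposition}
Theorem \ref{simple} holds if $T$ is of Lie type in characteristic $p$.
\end{proposition}
\begin{proof}
We use the notation of Section \ref{lie}, and put $D=2f\dim G$. As $|T|$ is large, we have $Q^{\dim G}\leq|T|^{1+\ep/10}$. It is therefore enough to show that
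\begin{equation}\label{aim}
|A(f)|\leq C_\ep\,Q^{D(1+\ep/10)}\,2^{\ep fm}
\end{equation}
for a constant $C_\ep$ depending only on $\ep$. The group $T$ has no exceptional Schur multiplier, so we may regard $M$ as a member of $\mathcal M_\sigma$. Let $\hat G$ be the image of $\tilde G$ in $\GL(M)$, and let $x\in A(f)$ have prime order $r$.

\emph{Field and graph-field automorphisms.} We may assume that $x$ is a power of $\psi$, where $\psi^r=\sigma$. Write $M$ as in Proposition \ref{steinberg}. Since $\psi$ fixes $M$ as a $\tilde G^\sigma$-module, uniqueness shows that all the $M_i$ are equal. Then $\psi$ acts projectively as the cyclic shift of the tensor factors. By Lemma \ref{tensor}, $r=2$ and $f\geq1/4$. By Proposition \ref{classes}(i), the number of these elements is at most $CQ^{(\dim G)/2}\leq CQ^D$.

\emph{The dimension of the remaining classes.} From now on $x$ is inner-diagonal or graph. A diagram automorphism that commutes with $\sigma$ permutes $\mathcal M_\sigma$. If it fixes $M$ as a $\tilde G^\sigma$-module, it therefore fixes $M$ as a $\tilde G$-module. So in either case $x$ is induced by an element $\hat x\in\GL(M)$ that normalises $\hat G$. We scale $\hat x$ so that $\rk(\hat x-1)\leq fm$.

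The $\hat G$-class of $\hat x$ lies in the coset $\hat G\hat x$ and has dimension at least $\dim x^G$. Proposition \ref{dimension} gives
\begin{equation}\label{dimclass}
\dim x^G\leq D.
\end{equation}
If $l$ exceeds a suitable constant $l_\ep$, then \eqref{aim} follows from Proposition \ref{classes}(iii).

\emph{Bounded rank.} Suppose that $l\leq l_\ep$, and let implied constants depend on $\ep$. By Guralnick and Saxl \cite{GS}, a bounded number of conjugates of $x$ generate a group containing $T$. These have no common eigenvector, so $f$ is bounded away from $0$. Thus $m^{O(1)}=O(2^{\ep fm})$, and it suffices to show that there are at most $m^{O(1)}Q^D$ elements $x$. For unipotent elements and graph automorphisms, this follows from \eqref{dimclass} and Proposition \ref{classes}(ii).

It remains to count the semisimple elements of $G^\sigma$ in $A(f)$. By Steinberg's tensor product theorem and Lemma \ref{tensor}(i), we may replace $M$ by a non-trivial $p$-restricted module that occurs, up to a Frobenius twist, as a tensor factor of $M$. The coefficients of its highest weight are less than $m$. So all its weights have coordinates $O(m)$.

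We may assume that $x$ lies in one of boundedly many $\sigma$-stable maximal tori $S$. A largest eigenspace $E$ of $x$ is a sum of weight spaces for $S$. The differences of the weights in $E$ are characters of $S$. Choose a maximal linearly independent set $\chi_1,\dots,\chi_{l-e}$ of these differences; there are at most $m^{2l}$ possibilities. Let $B\leq S$ be their common kernel, so that $x\in B$ and $\dim B=e$.

The torus $B^\circ$ acts projectively as scalars on $E$. It therefore lifts to an $e$-dimensional torus of $K^\times\hat G$ that acts trivially on $E$ and commutes with $\hat x$. By Proposition \ref{torus},
\begin{equation}\label{family}
\dim x^G+e\leq D.
\end{equation}

We claim that $|B\cap S^\sigma|\leq m^{O(1)}Q^e$. The endomorphism $\sigma$ acts on the character group of $S$ as $p^a\varphi$. Here $\varphi$ is one of boundedly many integer matrices, and some bounded power of $\varphi$ is multiplication by a power of $p$. Let $B_0$ be the common kernel of all the characters $\varphi^i\chi_j$. Then $B_0$ is $\sigma$-stable, and $B\cap S^\sigma\leq B_0\leq B$. Moreover $B_0$ is the common kernel of boundedly many characters with coordinates $O(m)$, so it has $m^{O(1)}$ components. Hence $|B_0^\sigma|\leq m^{O(1)}(Q+1)^e$, which proves the claim.

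By \eqref{family} and Proposition \ref{classes}(ii), each $x$ that gives rise to $B$ has $O(Q^{D-e})$ conjugates in $G^\sigma$. The total number of semisimple elements in $A(f)$ is therefore at most $m^{O(1)}Q^D$, as required.
\end{proof}

\section{Proof of Theorem \ref{main}: Irreducible groups}\label{secgen}

Let $V$ be a $K$-space, and let $H\leq\GL(V)$ be a finite group that permutes the summands of
\[
V=W_1\oplus\dots\oplus W_k
\]
transitively. Put $w=\dim W_i$ and $d=kw$. Let $N$ be the kernel of the permutation action, and let $N_i$ be the group induced by $N$ on $W_i$. We assume that
\begin{equation}\label{hyp}
\text{every characteristic subgroup of $N_i$ acts homogeneously on $W_i$.}
\end{equation}

Let $g\in H$ have prime order. If $g$ moves $W_i$, put $f_i=1/2$. Otherwise put
\[
f_i=\min\left\{\frac12,\ \frac{\rk\big((g-1)|_{W_i}\big)}{w}\right\}.
\]
The \emph{type} of $g$ consists of the permutation $\pi$ that it induces on the summands, together with the sequence $(f_1,\dots,f_k)$. Write $t=w\sum_if_i$, and let $a$ be the number of indices with $f_i>0$. A cycle of $\pi$ of length $r\geq2$ contributes $(r-1)w\geq rw/2$ to the rank of $g-1$. Hence
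\begin{equation}\label{rank}
\rk(g-1)\geq t.
\end{equation}
The main result of this section is the following count.

\begin{theorem}\label{count}
For every $\ep$ with $0<\ep<1$ there is a constant $C_\ep$ such that the number of elements of prime order in $H$ of any given type is at most
\[
C_\ep^{\,a}\,2^{3\ep t}\,|H|^{(2+\ep)t/d}.
\]
\end{theorem}

Below, $C_\ep$ denotes various constants that depend only on $\ep$. We enlarge $n_\ep$ so that $|\Aut(T)|\leq|T|^{1+\ep/2}$ for every simple group $T$ of order at least $n_\ep$.

\subsection{A single summand}\label{single}
By \eqref{hyp}, the layer of $N_i$ is homogeneous on $W_i$. Each of its irreducible constituents is a tensor product of non-trivial irreducible modules, one for each component. For a component with simple quotient $T$, denote this module by $M_T$. Then $\prod_T\dim M_T\leq w$. So there are at most $\log w$ components, and
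\begin{equation}\label{sumdim}
\sum_T\dim M_T\leq w.
\end{equation}

Call a component \emph{large} if $\log|T|>\log n_\ep+C_0(\log w)^2$. By Proposition \ref{degrees}, we can choose the absolute constant $C_0$ so that, for every large component, $T$ is alternating or of Lie type in characteristic $p$, and $|T|>\lfloor\log w\rfloor!$. Let $Y_i$ be the product of the Fitting subgroup of $N_i$ and the components that are not large.

\begin{lemma}\label{block}
Let $y\in\GL(W_i)$ have prime order $r$ and normalise $N_i$.
\begin{enumerate}
\item If $y$ normalises a component and induces the automorphism $x$ on its simple quotient $T$, then $x\in\Aut_{M_T}(T)$ and $\nu(x)\leq\nu(y)$.
\item If $y$ moves a component, then $\nu(y)\geq1/4$. If also $r$ is odd, then $\nu(y)\geq1/2$.
\item For $f>0$, the elements $y$ with $\rk(y-1)\leq fw$ induce at most $C_\ep2^{\ep fw}$ automorphisms of $Y_i$.
\end{enumerate}
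\end{lemma}
\begin{proof}
In (i), we can write $W_i=M_T\otimes M'$ and $y=y_1\otimes y_2$, where $y_1$ induces $x$. Now apply Lemma \ref{tensor}(i).

In (ii), use the product of $r$ components that are permuted cyclically by $y$. Their modules can be identified so that $W_i=M_T^{\otimes r}\otimes M'$ and $y=y_1\otimes y_2$. Since $y^r=1$, we can arrange that $y_1$ is the cyclic shift. Now apply both parts of Lemma \ref{tensor}.

For (iii), let $F$ be the Fitting subgroup of $N_i$. By \eqref{hyp}, every abelian characteristic subgroup of $N_i$ consists of scalars. So $F$ has class at most $2$, its centre $Z$ is scalar, and $|F:Z|\leq w^2$. An automorphism of $F$ that fixes $Z$ pointwise is determined by its action on $F/Z$, up to an element of $\Hom(F/Z,Z)$. Taking the components into account as well, we find that elements of $\GL(W_i)$ induce at most $2^{C_\ep(\log 2w)^3}$ automorphisms of $Y_i$.

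Suppose that some $y$ with $\rk(y-1)\leq fw$ acts non-trivially on $Y_i$. If $[y,u]\neq1$ for some $u\in F$, then either $[y,u]$ or some commutator $[[y,u],u']$ with $u'\in F$ is a non-identity scalar. This forces $w\leq4\rk(y-1)$, so $f\geq1/4$. If $y$ moves a component, then $f\geq1/4$ by (ii). Otherwise $y$ induces a non-trivial automorphism on a component that is not large, and (i) and Lemma \ref{crude} give $f\geq1/(C\log|T|)$.

In every case $fw\geq w/(C_\ep(\log2w)^2)$. Hence $2^{C_\ep(\log2w)^3}$ is at most a constant multiple of $2^{\ep fw}$.
\end{proof}

\subsection{Proof of Theorem \ref{count}}
Let $\Sigma_i$ be the direct product of the simple quotients of the large components of $N_i$, and put $\Sigma=\Sigma_1\times\dots\times\Sigma_k$. Then $H$ acts on $\Sigma$ by automorphisms. Let $R$ be the kernel of the action of $N$. Regard $N/R$ as a subgroup of $\Aut(\Sigma)$, and put $\Delta=(N/R)\cap\Sigma$. Thus
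\begin{equation}\label{order}
|R|\,|\Delta|\leq|H|.
\end{equation}

We claim that $\Delta$ projects onto each $\Sigma_i$. The group $(N/R)/\Delta$ embeds in $\prod_i\Out(\Sigma_i)$. Since simple groups have soluble outer automorphism groups, its non-abelian composition factors have order at most $\lfloor\log w\rfloor!$. The image of $N$ in $\Aut(\Sigma_i)$ contains $\Sigma_i$, and the simple factors of $\Sigma_i$ have larger order than this. The claim follows.

By Scott's lemma \cite[p.~328]{Sc}, we have $\Delta=\prod_{j\in J}\Delta_j$, where the $\Delta_j$ are full diagonal subgroups supported on disjoint sets of simple factors of $\Sigma$. By the claim, $\Delta_j$ involves at most one factor of each $\Sigma_i$. Let $I_j$ be the set of $i$ for which it involves one. The group $H$ normalises $\Delta$ and permutes the $\Delta_j$.

Fix a type, and put $\phi_j=\min\{f_i:i\in I_j\}$. As $H$ is transitive on the summands, the sum $\sum_{j:\,i\in I_j}(\log|\Delta_j|)/|I_j|$ does not depend on $i$. So it equals $(\log|\Delta|)/k$. Bounding each minimum by the corresponding average, we obtain
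\begin{equation}\label{average}
\sum_{j}\phi_j\log|\Delta_j|\leq\sum_if_i\sum_{j:\,i\in I_j}\frac{\log|\Delta_j|}{|I_j|}=\frac td\log|\Delta|.
\end{equation}
We now count the elements $g$ of our type in four steps.

\emph{Step 1: the permutation of the simple factors of $\Sigma$.} If $f_i<1/4$, then $g$ fixes every factor of $\Sigma_i$, by Lemma \ref{block}(ii). For any other $i$, there are at most $\lfloor\log w\rfloor!\leq C_\ep2^{\ep f_iw}$ ways to map the factors of $\Sigma_i$ to those of $\Sigma_{\pi(i)}$. So there are at most $C_\ep^{\,a}2^{\ep t}$ choices in all.

\emph{Step 2: the automorphism of $\Sigma$.} Given Step 1, this is determined by its restriction to $\Delta$, because every simple factor of $\Sigma$ is a quotient of $\Delta$. We consider the orbits of $\langle g\rangle$ on $J$ in turn. Note that $\phi_j$ is constant on each orbit.

If $\phi_j=1/2$, then there are at most $|\Aut(\Delta_j)|\leq|\Delta_j|^{(2+\ep)\phi_j}$ choices for the restriction of $g$ to $\Delta_j$.

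Suppose that $\phi_j<1/2$. For each such orbit choose $i\in I_j$ with $f_i=\phi_j$. Then $g$ fixes $W_i$. Let $T\cong\Delta_j$ be the factor of $\Sigma_i$ involved in $\Delta_j$.

If $g$ fixes $j$, then it normalises $T$. By Lemma \ref{block}(i) and Theorem \ref{simple}, the number of choices for its restriction to $\Delta_j$ is at most
\[
|\Delta_j|^{(2+\ep)\phi_j}\,2^{\ep f_i\dim M_T}.
\]
If $g$ moves $j$, then it moves $T$. By Lemma \ref{block}(ii), $g$ is an involution and $\phi_j\geq1/4$. Its restriction to $\Delta_j\times\Delta_j^g$ is determined by a single isomorphism $\Delta_j\to\Delta_j^g$. So the number of choices is at most $|\Aut(\Delta_j)|\leq|\Delta_j\times\Delta_j^g|^{(2+\ep)\phi_j}$.

Multiplying these bounds and using \eqref{sumdim} and \eqref{average}, we get at most $2^{\ep t}|\Delta|^{(2+\ep)t/d}$ choices in this step.

\emph{Step 3: the automorphisms of the groups $Y_i$ with $f_i<1/2$.} If $f_i=0$, then $g$ is trivial on $W_i$. By Lemma \ref{block}(iii), the remaining indices give at most $C_\ep^{\,a}2^{\ep t}$ choices.

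\emph{Step 4: the element itself.} Suppose that $g$ and $g'$ have our type and agree in Steps 1--3. Then $u=g^{-1}g'$ lies in $R$. Let $f_i<1/2$. The element induced by $u$ on $W_i$ centralises $Y_i$ and all the large components, so it centralises the generalised Fitting subgroup of $N_i$. It therefore lies in the centre of that subgroup, and is a scalar by \eqref{hyp}. Both $g$ and $g'$ have a fixed space of dimension greater than $w/2$ on $W_i$, so the scalar is $1$.

Hence $u\in R_S$, where $S=\{i:f_i=1/2\}$. By Lemma \ref{shearer}, there are at most $|R|^{|S|/k}\leq|R|^{2t/d}$ choices for $u$.

The theorem follows on multiplying the four bounds and using \eqref{order}. \qed

\subsection{Proof of Theorem \ref{main}}
Choose $\ep>0$ so small that
\[
\eta=1-\frac{2+\ep}{2+\delta}-3\ep>0.
\]
The constants $C_1$ and $C_2$ below depend only on $\delta$.

Consider a group $H\leq\GL_d(q)$ with $|H|^{2+\delta}\leq q^{db}$ whose action on $\overline{\F}_q^{\,d}$ satisfies the assumptions at the start of this section. By Theorem \ref{count}, the number of elements of prime order of a given type is at most
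\begin{equation}\label{pertype}
C_1^{\,a}\,q^{(1-\eta)bt}.
\end{equation}
By \eqref{rank}, each of them fixes a proportion at most $q^{-bt}$ of the $b$-tuples.

Given $(f_1,\dots,f_k)$, there are at most $k^a$ choices for $\pi$. Each $wf_i$ lies in $\frac12\mathbb Z$. Let $t_0\geq1/2$ be the least positive value of $wf_i$ that occurs. Every tuple that is not a base is fixed by an element of prime order. So the proportion of such tuples is at most
\begin{equation}\label{prob}
\Big(1+C_1k\sum_{\tau\in\frac12\mathbb Z,\ \tau\geq t_0}q^{-\eta b\tau}\Big)^k-1\ \leq\ \exp\big(C_2k^2q^{-\eta bt_0}\big)-1.
\end{equation}

\emph{Case {\rm(ii)}.} Replace $\F_q$ by the field $\End_H(V)$. This does not decrease $q$ or increase $d$, so we may assume that $H$ is absolutely irreducible. Choose a decomposition of $V\otimes\overline\F_q$ whose summands are permuted by $H$, with $k$ as large as possible. The stabiliser of a summand is then primitive on it, so \eqref{hyp} holds by Clifford's theorem. As $k\leq d$ and $q^b\geq(2d)^c$, the bound \eqref{prob} is less than $\delta$ when $c$ is large enough.

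\emph{Case {\rm(i)}.} Let $E$ be maximal among the subfields of $\End(V)$ that contain $\F_q$ and are normalised by $H$. Put $H_0=C_H(E)$.

If $g\in H\setminus H_0$, choose $\lambda\in E$ that does not commute with $g$. Then $C_V(g)\cap\lambda C_V(g)=0$, so $|C_V(g)|\leq|V|^{1/2}$. These elements together fix a proportion at most $|H|\,|V|^{-b/2}$ of the tuples. This is at most $|V|^{-\delta/5}$, which is less than $\delta/2$ for large $|V|$.

Now let $X$ be a characteristic subgroup of $H_0$. The algebra $E[X]\subseteq\End(V)$ is normalised by $H$. Since $H$ is irreducible, $E[X]$ has zero radical, and since $H$ is primitive, $E[X]$ is simple. Its centre is a field that contains $E$ and is normalised by $H$, so the centre is $E$. It follows that $X$ is homogeneous on $V\otimes_E\overline E$. Thus $H_0$, as an $E$-linear group, satisfies \eqref{hyp} with $k=1$.

We may assume that $H_0\neq1$. Put $\mu=|E|^{bt_0}$. By \eqref{prob}, the proportion of tuples fixed by a non-identity element of $H_0$ is at most $\exp(C_2\mu^{-\eta})-1$. It remains to show that $\mu\to\infty$ as $|V|\to\infty$.

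If $t_0=\frac12\dim_EV$, then $\mu\geq|V|^{1/2}$. Otherwise some $g\in H_0$ of prime order has $\rk_E(g-1)=t_0$. All its $H$-conjugates have the same type, so $|g^H|\leq C_1\mu$ by \eqref{pertype}. The subspaces $(g^h-1)V$ with $h\in H$ each have order at most $\mu$, and they span $V$ because $H$ is irreducible. Hence $|V|\leq\mu^{C_1\mu}$. This completes the proof of Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{cor}}
In cases (i) and (ii), Theorem \ref{main} shows that the set $\mathcal R$ of regular vectors has size greater than $|V|/2$. So $\mathcal R$ meets $v-\mathcal R$ for every $v\in V$.

In case (iii), we may assume that $k\geq2$. By Theorem \ref{main}(i), the group $L$ has at least
\[
\frac{|W_1|}{2|L|}\geq\frac12|W_1|^{1-1/(2+\delta)}
\]
regular orbits on $W_1$. Let $P$ be the transitive group induced by $H$ on the summands. By \cite[Theorem 1.2]{DHM}, the summands can be coloured with at most $48|P|^{1/k}$ colours so that only the identity of $P$ preserves the colouring. Now $|P|^{1/k}\leq|W_1|^{1/(2+\delta)}$. So for large $|W_1|$ we can assign distinct regular $L$-orbits to the colours.

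Choose $v_i\in W_i$ to be $H$-conjugate to a vector in the orbit assigned to the colour of $W_i$. An element of $H$ that fixes $v_1+\dots+v_k$ preserves the colouring. It therefore fixes each $W_i$ and each $v_i$, and so it is the identity. \qed

\end{document}
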